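\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rr}{\mathsf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title[Gaussian and stable limits for the stochastic wave equation]{Gaussian and stable limits for the stochastic wave equation at large times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At a fixed time, the average over $[-R,R]$ of the solution to the one-dimensional stochastic wave equation is asymptotically normal. We let the time $t$ tend to infinity with $R$, for space-time white noise and an asymptotically linear coefficient. There is a constant $\rho_*>0$ such that the central limit theorem holds if and only if $(\log R-\rho_*t)/\sqrt t\to+\infty$. If $\log R\sim\rho t$ with $0<\rho<\rho_*$, the limit is a symmetric stable law, and every index in $(0,2)$ occurs. We also find the exact growth of the moments of order $p\in(0,2]$. The main tool is an inequality of van den Berg--Kesten type for determinants of sign-changing solutions.
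\end{abstract}
\maketitle

\section{Introduction}

Let $\dot W$ be a space-time white noise on $\R_+\times\R$, and let $u$ solve
\begin{equation}\label{swe}
\partial_t^2u=\partial_x^2u+\sigma(u)\dot W,\qquad u(0,\cdot)=1,\quad \partial_tu(0,\cdot)=0,
\end{equation}
with $\sigma$ Lipschitz. In the formulation of Walsh \cite{Walsh}, this means
\[
u(t,x)=1+\frac12\int_0^t\int_\R\one_{\{|x-y|\le t-s\}}\sigma(u(s,y))W(ds,dy).
\]
For $R\ge1$, put
\[
G_R(t)=\int_{-R}^R\big(u(t,x)-1\big)dx,\qquad \sigma_R^2(t)={\rm Var}\,G_R(t).
\]
Delgado-Vences, Nualart and Zheng \cite{DNZ} proved that, for fixed $t$ and $\sigma(1)\ne0$, the law of $G_R(t)/\sigma_R(t)$ is within $C_tR^{-1/2}$ of $\mathcal N(0,1)$ in total variation.

When $\sigma$ grows linearly, the solution develops rare and exponentially high peaks as time passes. This raises two questions. How large must $R$ be, in terms of $t$, for the average to be Gaussian? What replaces the Gaussian law for smaller windows? We answer the first completely, and the second for all exponentially growing windows. Our standing assumption is that, for some $\theta\in(0,1)$,
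\begin{equation}\label{A}
\sigma(1)\neq0\qquad\text{and}\qquad|\sigma(x)-x|\le C(1+|x|^\theta).
\end{equation}
It includes the hyperbolic Anderson model $\sigma(x)=x$. Any other nonzero slope at infinity reduces to \eqref{A} by rescaling $(t,x)$.

The answers are expressed through the growth rates of the fractional moments.

\begin{theorem}\label{T1}
There is a real analytic function $\la$ on a neighborhood of $(0,2]$, which does not depend on $\sigma$, such that for every $p\in(0,2]$,
\[
\lim_{t\to\infty}e^{-\la(p)t}\,\E|u(t,x)|^p\quad\text{exists and belongs to }(0,\infty).
\]
Moreover, $\la>0$ and $\la''>0$ on $(0,2]$, $\la(0+)=0$ and $\la(2)=1/\sqrt2$.
\end{theorem}

Consequently $I(p)=p\la'(p)-\la(p)$ is an increasing bijection from $(0,2]$ onto $(0,\rho_*]$, where
\[
\rho_*=2\la'(2)-1/\sqrt2 .
\]
In the next two statements, $R=R(t)\ge1$ and $t\to\infty$.

\begin{theorem}\label{T2}
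Suppose that $(\log R-\rho_*t)/\sqrt t\to s\in[-\infty,+\infty]$, and let $Z\sim\mathcal N(0,1)$. Then
\[
\frac{G_R(t)}{\sigma_R(t)}\Rightarrow\mathcal N(0,v),\qquad v=P\Big(2\sqrt{\la''(2)}\,Z\le s\Big).
\]
In particular, $G_R(t)/\sigma_R(t)\Rightarrow Z$ if and only if $(\log R-\rho_*t)/\sqrt t\to+\infty$.
\end{theorem}

\begin{theorem}\label{T3}
Suppose that $t^{-1}\log R\to\rho\in(0,\rho_*)$. Define $\alpha,\alpha_t\in(0,2)$ by $I(\alpha)=\rho$ and $I(\alpha_t)=t^{-1}\log R$, and set $b_t=t^{-1/(2\alpha_t)}e^{t\la'(\alpha_t)}$. There is a constant $K_{\alpha,\sigma}\in(0,\infty)$ such that
\[
\E\exp\big(izG_R(t)/b_t\big)\longrightarrow\exp\big(-K_{\alpha,\sigma}|z|^\alpha\big),\qquad z\in\R.
\]
\end{theorem}

A stable limit requires the probability of a high peak up to a factor $1+o(1)$, so logarithmic asymptotics are not enough. Moreover, the solution changes sign and has no pathwise comparison principle. The new ingredient is the following inequality, a case of Proposition \ref{BK}. If $v_1,v_2$ solve the linear equation with the same noise and compactly supported data, then for $0<\beta\le1$,
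\begin{multline*}
\E\int_{\R^2}|v_1(t,x)v_2(t,y)-v_1(t,y)v_2(t,x)|^\beta dxdy\\
\le2\,\E\int_\R|v_1(t,x)|^\beta dx\ \E\int_\R|v_2(t,y)|^\beta dy .
\end{multline*}
The right side grows at rate $2\la(\beta)$, which we show to be strictly less than $\la(2\beta)$. Thus any two solutions are almost proportional on the events that carry the moment of order $2\beta$. From this we obtain a spectral gap for a family of transfer operators on the whole line, and then a local limit theorem for the logarithm of the peaks. The transfer operators are modeled on those of Guivarc'h and Le Page \cite{GL} for products of finite random matrices. An inequality of van den Berg--Kesten type for the heat equation was obtained in \cite{GHZ} from integrability; ours has a different form and an elementary proof.

The fixed-time theory began with \cite{HNV} for the heat equation, and \cite{DNZ} was extended to higher dimensions in, for instance, \cite{NZ,Ebina}. Growing windows have been studied for parabolic equations. Following the lattice results of \cite{CM}, Kim and Yi \cite{KY} showed, for the heat equation with space-time white noise, that the central limit theorem holds for large $\rho$ and fails for small $\rho$. Their two bounds match in the linear case, where the moment exponents are explicit. The pattern of limit laws in Theorems \ref{T2} and \ref{T3} is familiar from sums of independent random exponentials \cite{BKL,BBM}. Stable limits are also known for the parabolic Anderson model with a time-independent potential, on the lattice \cite{GS} and recently on the line \cite{KKY}. The latter paper recalls that they have long been expected for space-time white noise. For \eqref{swe}, intermittency and moment bounds are studied in \cite{CJKS,CGS}; we know of no earlier limit law for exponentially growing windows. Our proof uses that the noise is white in space, so it does not cover the case $H>1/2$ of \cite{DNZ}. It does not give a closed formula for $\la$.

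Section \ref{S2} contains preliminaries on the linear equation and the determinant inequality. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S4}. A lemma on moment exponents (Lemma \ref{exps}) is proved in the appendix.

The letters $C,c,\kappa$ stand for positive constants whose values may change. They may depend on $\sigma$ and on fixed exponents, and they depend on time only when a subscript says so.

\section{Preliminaries}\label{S2}

\subsection{The linear equation}
Let $\cH=L^2(\R)\times H^{-1}(\R)$ and $\cH^+=H^{1/4}(\R)\times H^{-3/4}(\R)$. We call $f=(f_0,f_1)\in\cH$ a \emph{state}, and write $\cH_c$ for the states with compact support. A state has \emph{width} $D\ge1$ if it is supported in an interval of length $D$. A bounded subset of $\cH^+$ with supports in a fixed bounded interval is relatively compact in $\cH$. Let $S_t$ be the free wave group and $e_x=(0,\delta_x)\in\cH^+$, so that $(S_te_x)_0=\frac12\one_{[x-t,x+t]}$.

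Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and define
\[
|f|_y=\|\chi(\cdot-y)f\|_\cH,\qquad\|f\|_p=\Big(\int_\R|f|_y^p\,dy\Big)^{1/p},\qquad\|f\|_\infty=\sup_y|f|_y .
\]
Let $(\phi_i)$ be a smooth partition of unity formed by equally spaced translates of a function supported in $[0,1]$. Multiplication by a $C^1_b$ function is bounded on $\cH$, and $\phi_i=\phi_i\chi(\cdot-z)$ for $z$ in an interval of length one. Hence, for $0<p\le q\le\infty$ with $p$ finite,
\begin{equation}\label{norms}
|f|_y^p\le C\int_{y-3}^{y+3}|f|_z^pdz,\qquad\|f\|_p^p\asymp\sum_i\|\phi_if\|_\cH^p,\qquad\|f\|_q\le C\|f\|_p .
\end{equation}
Also $\|f\|_2\asymp\|f\|_\cH$ and $\|S_tf\|_p\le C(1+t)^C\|f\|_p$. On states of width $D$, all these quasi-norms are comparable up to a power of $D$.

Let $(\mathcal F_t)$ be the filtration of $W$. We write $U_{s,t}f$ for the solution of
\begin{equation}\label{lin}
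U_{s,t}f=S_{t-s}f+\int_s^t\int_\R(U_{s,r}f)_0(x)\,S_{t-r}e_x\,W(dr,dx),
\end{equation}
and $U_t=U_{0,t}$. This is a stochastic evolution equation in $\cH$ with a Lipschitz Hilbert--Schmidt coefficient \cite[Chapter 7]{DZ}. Its solution is a continuous Markov process, linear in $f$, with mean $S_{t-s}f$. For all $q,T>0$,
\begin{equation}\label{reg}
\E\sup_{t\le T}\|U_tf\|_\cH^q+\sup_{t\le T}\E\|U_tf-S_tf\|_{\cH^+}^q\le C_T\|f\|_\cH^q .
\end{equation}
By finite speed of propagation, the restriction of $U_tf$ to an open interval depends only on $f$ and $W$ over the $t$-neighborhood of that interval. Therefore $U_t$ extends to data that are locally in $\cH$, and $|U_tf|_y$, $|U_tf|_z$ are independent when $|y-z|>2t+4$. Localizing \eqref{reg} and using Minkowski's inequality, we get
\begin{equation}\label{bdd}
\sup_{t\le T}\E\|U_tf\|_p^q\le C_T\|f\|_p^q,\qquad p,q>0 .
\end{equation}

In a short time, the noise can change the velocity by any bounded multiple of its coefficient.

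\begin{lemma}\label{kick}
Let $b(x,w)$ be measurable and Lipschitz in $w$ uniformly in $x$, with $b(\cdot,0)\in L^2$. Let $X_t$ be the state at time $t$ of the solution to $\partial_t^2w=\partial_x^2w+b(x,w)\dot W$ started from $f\in\cH$. Let $V$ be bounded and measurable with compact support, and let $O$ be a neighborhood of $f+(0,Vb(\cdot,f_0))$ in $\cH$. Then $P(X_\varepsilon\in O)>0$ for all small $\varepsilon>0$. If $b(x,w)=w$ and $\|f\|_\beta<\infty$ for some $\beta\le1$, the same holds for neighborhoods with respect to $\|\cdot\|_\beta$.
\end{lemma}

\begin{proof}
Add $V/\varepsilon$ to the noise during $[0,\varepsilon]$. By the Cameron--Martin theorem, the new solution $X^\varepsilon$ has a law equivalent to that of $X$. The path $Y_r=f+(r/\varepsilon)(0,Vb(\cdot,f_0))$ has constant first component. By strong continuity of $S$, it satisfies the mild equation of $X^\varepsilon$ up to an error that is $o(1)$ in $L^2(\Omega;\cH)$, uniformly in $r\le\varepsilon$. Thus
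\[
\E\|X^\varepsilon_r-Y_r\|_\cH^2\le o(1)+C\varepsilon^{-1}\int_0^r\E\|X^\varepsilon_s-Y_s\|_\cH^2ds,
\]
and Gronwall's lemma gives the first assertion. In the linear case, $X^\varepsilon_\varepsilon-U_\varepsilon f$ is supported in a fixed bounded interval. Also $\|U_\varepsilon f-f\|_\beta\to0$ in probability, by \eqref{bdd} and approximation from $\cH_c$. The second assertion follows.
\end{proof}

\subsection{Moment exponents}
For $p>0$, let $Z_t(p)=\sup\{\E\|U_tf\|_p^p:f\in\cH_c,\ \|f\|_p=1\}$. It is submultiplicative in $t$, so we may define
\[
\la(p)=\lim_{t\to\infty}t^{-1}\log Z_t(p)=\inf_{t>0}t^{-1}\log Z_t(p).
\]
The following facts are proved in the appendix.

\begin{lemma}\label{exps}
\begin{itemize}
\item[(i)] The function $\la$ is convex and positive, $\la(2)=1/\sqrt2$, and $\la(p)/p$ is strictly increasing.
\item[(ii)] For each $p>0$ there is a translation invariant function $A_p$ on $\cH_c$ such that $A_p(af)=|a|^pA_p(f)$ for $a\in\R$, $A_p^{1/(p\vee1)}$ is subadditive, and
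\[
\E A_p(U_tf)=e^{\la(p)t}A_p(f),\qquad c\|f\|_\infty^p\le A_p(f)\le C\|f\|_{p\wedge2}^p .
\]
\end{itemize}
\end{lemma}

\subsection{A determinant inequality}
Let $0<\beta<2$ and let $\nu$ be a $\sigma$-finite measure. For real $F,G\in L^\beta(\nu)$, put
\[
\cD_\nu(F,G)=\iint|F(s)G(s')-F(s')G(s)|^\beta\,\nu(ds)\nu(ds').
\]
If $F$ and $G$ are random, we also regard them as functions on the product space. Then $\E\cD_\nu(F,G)$ uses the same randomness at $s$ and $s'$, whereas $\cD_{\nu\otimes P}(F,G)$ uses independent copies.

\begin{proposition}\label{BK}
Let $\Gamma:\cH_c\to L^\beta(\nu)$ be linear, and continuous on the states supported in any given bounded interval. Then, for $f,g\in\cH_c$,
\begin{equation}\label{bk}
\E\,\cD_\nu(\Gamma U_tf,\Gamma U_tg)\le\cD_{\nu\otimes P}(\Gamma U_tf,\Gamma U_tg).
\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1:} We show that $\E\cD_\nu(F,G)\le\cD_{\nu\otimes P}(F,G)$ if $F$ is deterministic. The pairs with $F(s)F(s')=0$ contribute equally to both sides, so assume that $F$ does not vanish. Let $\mu$ be the image of $|F|^\beta\nu$ under $G/F$. This is a random measure on $\R$ with deterministic mass $m$. Since $|x|^\beta=c_\beta\int(1-\cos\xi x)|\xi|^{-1-\beta}d\xi$, the two sides are
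\[
c_\beta\int_\R\frac{m^2-\E|\hat\mu(\xi)|^2}{|\xi|^{1+\beta}}d\xi\qquad\text{and}\qquad c_\beta\int_\R\frac{m^2-|\E\hat\mu(\xi)|^2}{|\xi|^{1+\beta}}d\xi .
\]
Jensen's inequality compares them.

{\it Step 2:} Let $L_1,\dots,L_n$ be independent linear maps. Suppose each is either some $S_\varepsilon$ or has the form $Lf=f+l(f)\zeta$, where $l$ is a deterministic bounded functional and $\zeta$ is a square integrable random state supported in a fixed bounded interval. We claim that \eqref{bk} holds for every $\Gamma$ when $U_t$ is replaced by $L_n\cdots L_1$.

For $n=1$, both sides are unchanged if we act on the pair $(f,g)$ by a matrix of determinant one. We may therefore assume $l(f)=0$, and Step 1 applies. For general $n$, condition on $L_1,\dots,L_{n-1}$ and use the case $n=1$. This replaces $\Gamma$ by the deterministic map $\Gamma L_n:\cH_c\to L^\beta(\nu\otimes P)$, and the claim follows by induction.

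{\it Step 3:} Let $\varepsilon=t/n$, and let $\Pi_\varepsilon$ be averaging over the intervals $J_i=[i\varepsilon,(i+1)\varepsilon)$. Define $X_0=f$ and
\[
X_{k+1}=S_\varepsilon\Big(X_k+\int_{k\varepsilon}^{(k+1)\varepsilon}\int_\R\big(\Pi_\varepsilon(X_k)_0\big)(x)\,e_x\,W(dr,dx)\Big).
\]
The bracket equals $X_k+\sum_il_i(X_k)\zeta_{k,i}$, where $l_i(f)=\varepsilon^{-1}\int_{J_i}f_0$ and the states $\zeta_{k,i}$ are independent with zero first component. Hence it is a product of maps as in Step 2. Only finitely many of them act, because the supports stay in a bounded interval that does not depend on $n$.

The $\Pi_\varepsilon$ are contractions of $L^2$ converging strongly to the identity. It\^o's isometry and Gronwall's lemma then give $X_n\to U_tf$ in $L^2(\Omega;\cH)$. We pass to the limit in Step 2, using Fatou's lemma on the left and the continuity of $\cD_{\nu\otimes P}$ on the right.
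\end{proof}

Let $\beta\le1$, let $\mathcal G$ be an isonormal process on $\cH$ defined on another probability space, and take $\Gamma f(y,\omega)=c\,\mathcal G(\chi(\cdot-y)f)(\omega)$. For a suitable $c$ we have $\|\Gamma f\|_{L^\beta}=\|f\|_\beta$. Factoring out $|F(s)|^\beta$ shows that
\[
\|F\|_{L^\beta}^\beta\inf_{a\in\R}\|G-aF\|_{L^\beta}^\beta\le\cD(F,G)\le2\|F\|_{L^\beta}^\beta\|G\|_{L^\beta}^\beta .
\]
So \eqref{bk} yields
\begin{equation}\label{align}
\E\Big[\|U_tf\|_\beta^\beta\inf_{a\in\R}\|U_tg-aU_tf\|_\beta^\beta\Big]\le2Z_t(\beta)^2\|f\|_\beta^\beta\|g\|_\beta^\beta .
\end{equation}
By Fatou's lemma, this extends to all $f,g$ with $\|f\|_\beta,\|g\|_\beta<\infty$.

\section{Proof of Theorem \ref{T1}}\label{S3}

Fix $\alpha\in(0,2]$. In this section $\beta=\alpha/2$, $\la_\alpha=\la(\alpha)$, $A=A_\alpha$ and $\|\cdot\|=\|\cdot\|_\beta$. By Lemma \ref{exps},
\begin{equation}\label{gap}
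0<2\la(\beta)<\la_\alpha .
\end{equation}
The space $\cE=\{f\in\cH:\|f\|<\infty\}$ is complete for the metric $\|f-g\|^\beta$, and $\cH_c$ is dense in it. The function $A$ and its properties extend to $\cE$ by continuity. The functional $\mm(f)=\int f_0(x)dx$ satisfies $|\mm(f)|\le C\|f\|$.

Write $\|U_tf\|^\alpha=\iint|U_tf|_y^\beta|U_tf|_z^\beta dydz$, and use independence when $|y-z|>2t+4$. This gives
\[
\E\|U_tf\|^\alpha\le Z_t(\beta)^2\|f\|^\alpha+C_t\|f\|_\alpha^\alpha .
\]
For every $\delta>0$, we have $\|f\|_\alpha^\alpha\le\|f\|^\beta\|f\|_\infty^\beta\le\delta\|f\|^\alpha+C_\delta A(f)$. By \eqref{gap}, there is therefore a time $t_0$ with $e^{-\la_\alpha t_0}\E\|U_{t_0}f\|^\alpha\le\frac12\|f\|^\alpha+CA(f)$. Iteration gives
\begin{equation}\label{lyap}
e^{-\la_\alpha t}\,\E\|U_tf\|^\alpha\le Ce^{-\kappa t}\|f\|^\alpha+CA(f).
\end{equation}

\subsection{Transfer operators}
Let $\cB$ be the Banach space of complex functions on $\cE\setminus\{0\}$ that are invariant under translations and under multiplication by positive scalars, with finite norm
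\[
\|F\|_\cB=|F|_\infty+\sup_{f\neq g}\frac{\|f\|^\beta|F(f)-F(g)|}{\|f-g\|^\beta},\qquad|F|_\infty=\sup|F|.
\]
For complex $p$ with $q=\operatorname{Re}p>\beta$, set $F^{(p)}(f)=\|f\|^pF(f)$ and $F^{(p)}(0)=0$. Then
\begin{equation}\label{hold}
|F^{(p)}(f)-F^{(p)}(g)|\le K\|f-g\|^\beta\big(\|f\|\vee\|g\|\big)^{q-\beta}
\end{equation}
with $K=C\|F\|_\cB$. Conversely, a translation invariant, positively $p$-homogeneous function that satisfies \eqref{hold} equals $F^{(p)}$ for some $F$ with $\|F\|_\cB\le CK$. Both constants $C$ are locally uniform in $p$. For example, $A=h^{(\alpha)}$ for some $h\in\cB$. Define
\[
(T_p^tF)^{(p)}(f)=\E F^{(p)}(U_tf).
\]
By \eqref{bdd}, \eqref{hold} and H\"older's inequality, $(T_p^t)_{t\ge0}$ is a semigroup of bounded operators on $\cB$. The map $p\mapsto T_p^t$ is locally bounded and pointwise analytic, hence analytic in norm.

\begin{proposition}\label{LY}
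Let $\operatorname{Re}p=\alpha$. There are compact sets $\cK_t\subset\cE\setminus\{0\}$ such that, for $t\ge1$,
\begin{align}
\|T_p^tF\|_\cB&\le Ce^{(\la_\alpha-\kappa)t}\|F\|_\cB+Ce^{\la_\alpha t}|F|_\infty,\label{ly1}\\
|T_p^tF|_\infty&\le Ce^{(\la_\alpha-\kappa)t}\|F\|_\cB+C_t\sup_{\cK_t}|F| .\label{ly2}
\end{align}
\end{proposition}

\begin{proof}
Let $\|g\|\le\|f\|=1$, $X=U_tf$ and $H=U_t(g-f)$. If $\|H\|^\beta\ge\|X\|^\beta/8$, then $|F^{(p)}(X+H)-F^{(p)}(X)|\le C|F|_\infty\|H\|^\alpha$. Otherwise write $H=aX+H'$ with $\|H'\|$ minimal. Then $|a|\le|a|^\beta\le2\|H\|^\beta/\|X\|^\beta\le1/4$. Comparing both terms with $F^{(p)}((1+a)X)=(1+a)^pF^{(p)}(X)$, we obtain
\[
|F^{(p)}(X+H)-F^{(p)}(X)|\le C\|F\|_\cB\|H'\|^\beta\|X\|^\beta+C|F|_\infty\|H\|^\beta\|X\|^\beta .
\]
Taking expectations and using \eqref{align}, \eqref{gap} and \eqref{lyap} proves \eqref{ly1}.

For \eqref{ly2}, let $Y=X-S_tf$. Since $Z_t(\beta)\ge1$, we have $\E\|Y\|^\beta\le Ct^CZ_t(\beta)$. By \eqref{hold}, replacing $\E F^{(p)}(X)$ with $\E F^{(p)}(Y)$ costs at most $Ct^CZ_t(\beta)\|F\|_\cB$.

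Let $\psi_y$ be a smooth cutoff, with uniformly bounded derivatives, that equals one within distance $2t+7$ of $y$ and zero beyond distance $2t+8$. The function $\pi(y)=|Y|_y^\beta/\|Y\|^\beta$ is a probability density, bounded by $C$. By \eqref{hold} and independence,
\begin{align*}
\E\int\pi(y)|F^{(p)}(Y)-F^{(p)}(\psi_yY)|dy&\le C\|F\|_\cB\,\E\iint_{|y-z|>2t+4}|Y|_y^\beta|Y|_z^\beta dydz\\
&\le Ct^CZ_t(\beta)^2\|F\|_\cB .
\end{align*}
Both errors are acceptable by \eqref{gap}. It remains to bound $\int\E|F^{(p)}(\psi_yY)|dy$.

Put $M_y=\sup_{|z-y|\le3t+9}|f|_z$. Then $\int M_y^\alpha dy\le C_t$, and $\E\|\psi_yY\|_{\cH^+}^4\le C_tM_y^4$ by \eqref{reg}. Let $\cK_t$ consist of the states $g$ supported in $[-2t-8,2t+8]$ with $\|g\|_{\cH^+}\le K$ and $\|g\|\ge1/K$. Translate $\psi_yY/M_y$ to the origin, and distinguish whether it lies in $\cK_t$. We get
\[
\int\E|F^{(p)}(\psi_yY)|dy\le C_t\sup_{\cK_t}|F|+C_t\big(K^{-\alpha}+K^{\alpha-4}\big)|F|_\infty .
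\]
Choosing $K$ large in terms of $t$ finishes the proof.
\end{proof}

The unit sphere of $\cE$ is not compact modulo translations. The next lemma is a substitute. Consider the Markov operators
\[
P_t\Psi(f)=\frac{e^{-\la_\alpha t}}{A(f)}\E\big[A(U_tf)\Psi(U_tf)\big],\qquad f\in\cE\setminus\{0\}.
\]

\begin{lemma}\label{zero}
Let $\Psi\ge0$ be bounded and continuous on $\cE\setminus\{0\}$, and invariant under translations and positive scalars. If $\inf_f\limsup_{t\to\infty}P_t\Psi(f)=0$, then $\Psi$ has a zero.
\end{lemma}

\begin{proof}
Let $F_k(f)$ be the infimum of $\|f-g\|^\beta/\|f\|^\beta$ over all multiples $g$ of translates of elements of $\cK_k$. Then $\|F_k\|_\cB\le C$ and $F_k=0$ on $\cK_k$. By \eqref{ly2}, \eqref{lyap} and $A\le C\|\cdot\|^\alpha$,
\[
\limsup_{t\to\infty}P_tF_k(f)\le Ce^{-\kappa k}\qquad\text{for every }f .
\]
For each $n$, we can thus choose $f$ and $t$ with $P_t(n\Psi+\sum_{k\le n}e^{\kappa k/2}F_k)(f)\le C$. So there is a unit vector $g_n$ with $\Psi(g_n)\le C/n$ and $F_k(g_n)\le Ce^{-\kappa k/2}$ for all $k\le n$. The sequence $(g_n)$ is totally bounded modulo translations. A subsequence of translates converges in $\cE$, and $\Psi$ vanishes at the limit.
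\end{proof}

\begin{proposition}\label{spec}
The function $\la$ extends analytically to a complex disc $\mathcal U$ centered at $\alpha$. There are analytic families $h_p\in\cB$ and $\nu_p\in\cB^*$, $p\in\mathcal U$, with the following properties.
\begin{itemize}
\item[(i)] $T_p^th_p=e^{\la(p)t}h_p$ and $\|T_p^tF-e^{\la(p)t}\nu_p(F)h_p\|_\cB\le Ce^{(\la_\alpha-\kappa)t}\|F\|_\cB$. If $F$ is odd, then $\nu_p(F)=0$.
\item[(ii)] For each compact $Q\subset\R\setminus\{0\}$, there are $C,\kappa$ such that $T_{q+i\xi}^t$ has norm at most $Ce^{(\la_\alpha-\kappa)t}$ for $\xi\in Q$ and all real $q$ close to $\alpha$.
\item[(iii)] $\la''(\alpha)>0$.
\item[(iv)] If $F\ge0$, and $F(f)>0$ whenever $\mm(f)\ne0$, then $\nu_\alpha(F)>0$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: Quasi-compactness.} Let $p=\alpha+i\xi$. Proposition \ref{LY} shows that $e^{-\la_\alpha t}T_p^t$ is bounded in $t$, and that
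\[
\|T_p^{2t}F\|_\cB\le Ce^{(2\la_\alpha-\kappa)t}\|F\|_\cB+C_t\sup_{\cK_t}|F|.
\]
By the Arzel\`a--Ascoli theorem, the image of the unit ball under $T_p^{2t}$ is covered by finitely many balls of radius $Ce^{(2\la_\alpha-\kappa)t}$. Nussbaum's formula \cite{Nu} says that the essential spectral radius of an operator $T$ is the limit of the $n$th root of the infimum of such radii for $T^n$. Hence the essential spectral radius of $T_p^1$ is less than $e^{\la_\alpha}$. Its spectrum on the circle of radius $e^{\la_\alpha}$ consists of finitely many semisimple eigenvalues of finite multiplicity.

On each of these eigenspaces, $T_p^t$ is an exponential times a continuous periodic group. So the eigenspace is spanned by even or odd functions $F\neq0$ such that
\begin{equation}\label{eig}
T_p^tF=e^{(\la_\alpha+i\vartheta)t}F\qquad\text{for all $t\ge0$ and some $\vartheta\in\R$.}
\end{equation}

{\it Step 2: Equation \eqref{eig} forces $\xi=\vartheta=0$ and $F\in\mathbb Ch$.} By \eqref{lyap}, the continuous function $\Phi=F^{(p)}/A$ is bounded. It satisfies $P_t\Phi=e^{i\vartheta t}\Phi$. Let $m=\sup|\Phi|>0$. Since $P_t(m-|\Phi|)\le m-|\Phi|$, Lemma \ref{zero} gives an $f$ with $|\Phi(f)|=m$. For every such $f$,
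\begin{equation}\label{rigid}
\Phi(U_tf)=e^{i\vartheta t}\Phi(f)\qquad\text{a.s. on }\{U_tf\ne0\}.
\end{equation}
As $\E U_tf=S_tf$, we may replace $f$ by a realization of $U_tf$ and assume $f_0\ne0$.

Let $B$ be any bounded set of positive measure on which $|f_0|$ is bounded away from zero, and let $g_B=(0,\one_B)$. Lemma \ref{kick} with $V=k\one_B/f_0$, together with \eqref{rigid}, gives $\Phi(f+kg_B)=\Phi(f)$ for all real $k$. On the other hand,
\[
\Phi(f+kg_B)=|k|^{i\xi}(\operatorname{sgn}k)^j\,\Phi(g_B+f/k),
\]
where $j=0$ if $F$ is even and $j=1$ if $F$ is odd. Letting $k\to\pm\infty$, we find that $\xi=0$, $j=0$ and $\Phi(g_B)=\Phi(f)$.

For two states with nonzero first components, the sets $B$ can be chosen to be translates of each other. Hence $\Phi$ takes the same value at all maximizers of $|\Phi|$ with nonzero first component. Now \eqref{rigid} for small $t$ gives $\vartheta=0$. We may then assume that $\Phi$ is real. Apply the argument to $\Phi+m$ and $\Phi-m$, unless one of them is identically zero. It shows that the maximum and the minimum of $\Phi$ both equal $\Phi(g_B)$ for a common $B$. Thus $\Phi$ is constant.

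{\it Step 3: Perturbation.} Assertion (ii) follows from the upper semicontinuity of the spectrum. Also, $e^{\la_\alpha}$ is a simple eigenvalue of $T_\alpha^1$, with eigenfunction $h$, and the rest of the spectrum lies in a smaller disc. Analytic perturbation theory \cite[Chapter VII]{Kato} gives a simple eigenvalue $e^{\Lambda(p)}$ of $T_p^1$, with projection $\nu_p(\cdot)h_p$, and the bound in (i) with $\Lambda$ in place of $\la$ for integer $t$.

The projection commutes with $F\mapsto F(-\,\cdot)$ and with $T_p^t$. Therefore $h_p$ is even, $\nu_p$ vanishes on odd functions, and $T_p^th_p=z_p(t)h_p$. For real $p$, the function $z_p$ is real, continuous and multiplicative, so $z_p(t)=e^{\Lambda(p)t}$. By analyticity this holds on $\mathcal U$, and the bound extends to real $t$.

The functional $\nu_\alpha$ is positive and $\nu_\alpha(h)>0$, so $\nu_\alpha(1)>0$. For real $p$ and a unit vector $f\in\cH_c$, Lemma \ref{exps}(ii) gives $T_p^t1(f)=e^{\la(p)t+o(t)}$. Hence $\Lambda=\la$ near $\alpha$, which proves (i).

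{\it Step 4: Proof of (iii).} For $\|f\|=1$, the function
\[
\xi\mapsto e^{-i\xi t\la'(\alpha)}\,T_{\alpha+i\xi}^t1(f)/T_\alpha^t1(f)
\]
is a characteristic function. By (i) and Cauchy's estimates, its second derivative at zero is $-t\la''(\alpha)+O(1)$. If $\la''(\alpha)=0$, its modulus stays above $1/2$ at some small fixed $\xi\ne0$. This contradicts (ii).

{\it Step 5: Proof of (iv).} Suppose $\nu_\alpha(F)=0$, and let $\Psi=\int_0^1T_\alpha^sF\,ds$. By (i), $P_t\Psi\to0$ pointwise. By Lemma \ref{zero}, $\Psi(g)=0$ for some $g\ne0$. Then $\mm(U_sg)=0$ a.s. for some $s>0$. But $\mm(S_re_x)=r$, so \eqref{lin} gives
\[
{\rm Var}\,\mm(U_sg)\ge\int_0^s(s-r)^2\|(S_rg)_0\|_{L^2}^2dr>0 .\qedhere
\]
\end{proof}

From now on we shrink $\mathcal U$ whenever necessary.

\subsection{The nonlinear equation}
Let $\tilde\sigma(w)=\sigma(1+w)-w$, so that $|\tilde\sigma(w)|\le C(1+|w|^\theta)$. For an interval $J$, let $w_t^J$ be the state at time $t$ of the solution to
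\[
\partial_t^2w=\partial_x^2w+\big(w+\one_J(x)\tilde\sigma(w)\big)\dot W
\]
with zero initial data. It is centered. It is supported in the $t$-neighborhood of $J$ and depends only on the noise over that neighborhood. We write $w^L=w^{[0,L]}$ for integers $L\ge1$, and $w=w^\R=(u-1,\partial_tu)$.

For $s\le t\le s+1$, we have
\begin{equation}\label{step}
\E\big[|w_t^J-U_{s,t}w_s^J|_y^4\,\big|\,\mathcal F_s\big]\le C\Big(1+\sup_{|z-y|\le4}|w_s^J|_z\Big)^{4\theta}.
\end{equation}
Indeed, by finite speed of propagation we may cut off $w_s^J$ and $J$ outside $[y-4,y+4]$. The conditional fourth moment of the resulting solution in $C([s,s+1];\cH)$ is at most $C(1+\sup_{|z-y|\le4}|w_s^J|_z)^4$. The difference in \eqref{step} solves the linear equation with the extra forcing $\one_J\tilde\sigma(w)\dot W$. Since $\|\one_J\tilde\sigma(w)\|_{L^2}\le C(1+\|w\|_{L^2})^\theta$, the Burkholder and Gronwall inequalities give \eqref{step}.

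For real $q\in\mathcal U$, put
\[
[Y]=(\E\|Y\|^q)^{\beta/q},\qquad\rr=e^{\beta\la(q)/q}>1,\qquad\theta'=(1+\theta)/2 .
\]
The bracket satisfies the triangle inequality. By Proposition \ref{spec}(i), $[U_{s,t}Y]\le C\rr^{t-s}[Y]$ for $\mathcal F_s$-measurable $Y$, uniformly in $q$.

\begin{lemma}\label{stab}
Let $s_0\in[0,1]$ and $K,\Xi\ge1$. Let $(Y_t)_{t\ge s_0}$ be adapted, with $[Y_{s_0}]<\infty$ and
\[
[Y_t-U_{s,t}Y_s]\le K\big(\Xi\,\rr^{\theta's}+(1+s)[Y_s]^\theta\big),\qquad s_0\le s\le t\le s+1 .
\]
Then $M=\sup_t\rr^{-t}[Y_t]\le C([Y_{s_0}]+K\Xi+K^{1/(1-\theta)})$, and
\[
[Y_t-U_{s,t}Y_s]\le CK(\Xi+M^\theta)\,\rr^{t-(1-\theta')s},\qquad s_0\le s\le t .
\]
\end{lemma}

\begin{proof}
With $t_k=(s+k)\wedge t$, we have
\[
Y_t-U_{s,t}Y_s=\sum_kU_{t_{k+1},t}\big(Y_{t_{k+1}}-U_{t_k,t_{k+1}}Y_{t_k}\big).
\]
Summing a geometric series gives the second bound, with the finite number $M_t=\sup_{s'\le t}\rr^{-s'}[Y_{s'}]$ in place of $M$. Taking $s=s_0$ gives $M_t\le C[Y_{s_0}]+CK(\Xi+M_t^\theta)$, and the first bound follows.
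\end{proof}

If $|J|\le L$, the difference in \eqref{step} is supported within distance one of $J$. So Lemma \ref{stab} applies to $w^J$ with $s_0=0$, $K=CL$ and $\Xi=1$:
\begin{equation}\label{wL}
[w_t^J]\le CL^C\rr^t,\qquad[w_t^J-U_{s,t}w_s^J]\le CL^C\rr^te^{-\kappa s}.
\end{equation}
Only $J\cap[y-t-2,y+t+2]$ affects $|w_t^J|_y$. Hence, for all intervals $J$ and all $y$,
\begin{equation}\label{local}
\E|w_t^J|_y^q\le C(1+t)^Ce^{\la(q)t}.
\end{equation}

\begin{proposition}\label{mellin}
There are analytic functions $a_L$ and $a$ on $\mathcal U$ such that, uniformly in $p\in\mathcal U$ and $\|F\|_\cB\le1$,
\begin{equation}\label{mel}
\E F^{(p)}(w_t^L)=e^{\la(p)t}\big(a_L(p)\nu_p(F)+O(L^Ce^{-\kappa t})\big).
\end{equation}
Moreover, $a_L(p)=La(p)+O(1)$ and $a(\alpha)>0$. For $q,\xi$ as in Proposition \ref{spec}(ii),
\begin{equation}\label{mel2}
|\E F^{(q+i\xi)}(w_t^L)|\le CL^Ce^{(\la(q)-\kappa)t}.
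\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1: The expansions.} Let $q=\operatorname{Re}p$. By \eqref{hold}, \eqref{wL} and H\"older's inequality,
\begin{equation}\label{cmp}
\E F^{(p)}(w_t^L)=\E(T_p^{t-s}F)^{(p)}(w_s^L)+O\big(L^Ce^{\la(q)t-\kappa s}\big).
\end{equation}
Take $F=h_p$ and $t\le s+1$. Since $\la(q)-\operatorname{Re}\la(p)$ is small on $\mathcal U$, the quantity $e^{-\la(p)s}\E h_p^{(p)}(w_s^L)$ converges to a limit $a_L(p)$, with error $O(L^Ce^{-\kappa s})$. Now take $s=t/2$ in \eqref{cmp} and use Proposition \ref{spec}(i), (ii). This gives \eqref{mel} and \eqref{mel2}.

{\it Step 2: Dependence on $L$.} The function $f\mapsto\int|f|_y^pdy$ satisfies \eqref{hold}. Write it as $H_p^{(p)}$, with $H_p\in\cB$ analytic in $p$. By Proposition \ref{spec}(iv), $\nu_\alpha(H_\alpha)>0$. The law of $|w_t^J|_y$ depends only on $(J-y)\cap[-t-2,t+2]$. Therefore, for $L\ge2t+5$,
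\begin{align*}
\E|w_t|_0^p&=\E H_p^{(p)}(w_t^{L+1})-\E H_p^{(p)}(w_t^L)\\
&=e^{\la(p)t}\Big(\big(a_{L+1}(p)-a_L(p)\big)\nu_p(H_p)+O(L^Ce^{-\kappa t})\Big).
\end{align*}
The left side does not depend on $L$. Comparing $L$ and $L+1$ at $t=(L-5)/2$, we see that $a_{L+1}-a_L$ converges exponentially fast to a limit $a$. So $a_L=La+O(1)$, and
\begin{equation}\label{bulk}
e^{-\la_\alpha t}\,\E|w_t|_0^\alpha=a(\alpha)\nu_\alpha(H_\alpha)+O(e^{-\kappa t}).
\end{equation}

{\it Step 3: Positivity.} By \eqref{bulk}, it suffices to prove that $\E|w_t|_0^\alpha\ge ct^{-2}e^{\la_\alpha t}$ for $t\ge1$. Let $s_0\in(0,1]$. Obtain $W'$ from $W$ by resampling the noise in the box $[0,s_0]\times[-3,3]$, and let $w'$ be the corresponding solution. The difference $\Delta_t=w_t-w_t'$ is supported in $[-t-3,t+3]$.

Take $q=\alpha$, and condition on both noises up to time $s_0$. In this step $[\cdot]$ refers to the conditional expectation $\E'$. Define
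\[
\zeta_k=\E'\sup_{k\le s\le k+1}\ \sup_{|z|\le k+11}|w_s'|_z^\alpha,\qquad\Xi=1+\sum_{k\ge0}(1+k)\rr^{-\theta'k}\zeta_k^{\theta/2}.
\]
Then $\Xi$ is a function of $W'$ alone. By \eqref{local} and the local moment bound used for \eqref{step}, $\E\zeta_k\le C(1+k)^C\rr^{2k}$. So $\E\Xi\le C$, uniformly in $s_0$. Apply \eqref{step} to $w$ and to $w'$, and use $|w_s|_z\le|w_s'|_z+C\|\Delta_s\|$. This shows that $\Delta$ satisfies the hypothesis of Lemma \ref{stab} with this $\Xi$ and $K=C$.

Let $m=\|\Delta_{s_0}\|^\beta$. Since $\Delta_{s_0}$ has bounded width, Lemma \ref{exps}(ii) gives $[U_{s_0,t}\Delta_{s_0}]\ge cm\rr^t$. Hence
\begin{equation}\label{low}
[\Delta_t]\ge\rr^t\big(cm-C\Xi-C(m+\Xi)^\theta\big),
\end{equation}
with constants independent of $s_0$. Choose $K_0$ such that $P(\Xi+|w'_{s_0}|_0\le K_0)\ge1/2$ for all $s_0$. Then choose $K_1$ such that, on this event, $|w_{s_0}|_0\ge K_1$ makes the right side of \eqref{low} at least $\rr^t$.

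The variable $|w_{s_0}|_0=|w_{s_0}^{[-3,3]}|_0$ depends only on $W$ in the box, so it is independent of $W'$. Since $\tilde\sigma(0)=\sigma(1)\neq0$, Lemma \ref{kick} shows that it exceeds $K_1$ with positive probability if $s_0$ is small. Fix such an $s_0$. Then
\[
ce^{\la_\alpha t}\le\E\|\Delta_t\|^\alpha\le Ct\,\E\|\Delta_t\|_\alpha^\alpha\le Ct^2\,\E|w_t|_0^\alpha .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F^{(\alpha)}(f)=\int|f_0(x)|^\alpha dx$. It satisfies \eqref{hold}, because $\big||x|^\alpha-|y|^\alpha\big|\le|x-y|^\beta(|x|^\beta+|y|^\beta)$ and $\|f_0\|_{L^\alpha}\le C\|f\|$. Taking the increment in $L$ as in Step 2, we get
\[
e^{-\la_\alpha t}\,\E|u(t,x)-1|^\alpha\longrightarrow a(\alpha)\nu_\alpha(F).
\]
The limit is positive by Propositions \ref{spec}(iv) and \ref{mellin}. As $\la_\alpha>0$, we may replace $u-1$ by $u$. Since $\alpha\in(0,2]$ was arbitrary, the other assertions follow from Lemma \ref{exps} and Proposition \ref{spec}.
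\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S4}

We use Section \ref{S3} with $\alpha=2$ for Theorem \ref{T2}, and with $\alpha=I^{-1}(\rho)$ for Theorem \ref{T3}. Let $t\ge1$.

We first reduce $G_R(t)$ to a sum of independent terms. Given $L$, place $N=\lfloor2R/(L+2t+1)\rfloor$ intervals $J_j$ of length $L$ in $[-R,R]$, with gaps of length $2t+1$. The variables $X_j=\mm(w_t^{J_j})$ are independent copies of the centered variable $X=\mm(w_t^L)$. The difference $G_R(t)-\sum_jX_j$ is the integral of
\[
\one_{[-R,R]}(w_t)_0-\sum_j(w_t^{J_j})_0 .
\]
This function vanishes at $x$ if $[x-t,x+t]$ lies in some $J_j$. So it is supported in $O(Nt+L+t)$ unit intervals. Its integrals over them are centered, split into $O(t)$ families of independent variables, and obey the moment bound in \eqref{local}.

For independent centered variables, $\E|\sum\xi_i|^q\le2\sum\E|\xi_i|^q$ if $1\le q\le2$ \cite{BE}; for $q<1$ this follows from subadditivity. Hence there is $C_0$ such that, for $q\le2$ close to $\alpha$ and $L\ge t$,
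\begin{equation}\label{blocks}
\E\Big|G_R(t)-\sum_{j=1}^NX_j\Big|^q\le Ct^{C_0}(Nt+L)e^{\la(q)t}.
\end{equation}
The same argument gives
\begin{equation}\label{crude}
\E|G_R(t)|^q\le Ct^{C_0}Re^{\la(q)t}.
\end{equation}

From now on $L=\lceil t^{C_0+2}\rceil$. The functions $|\mm|^p$ and $|\mm|^p\operatorname{sgn}\mm$ satisfy \eqref{hold}, and the second is odd. By Propositions \ref{spec} and \ref{mellin}, uniformly in $p\in\mathcal U$,
\begin{equation}\label{X}
\E|X|^p=Le^{\la(p)t}\big(B(p)+o(1)\big),\qquad\E\big[|X|^p\operatorname{sgn}X\big]=O\big(e^{(\la(\operatorname{Re}p)-\kappa)t}\big),
\end{equation}
where $B$ is analytic and $B(\alpha)>0$.

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1} and \eqref{A} give $\E\sigma^2(u(r,0))\ge ce^{\la(2)r}$ for large $r$. It\^o's isometry, restricted to times in $[t-1,t-\frac12]$, then gives $\sigma_R^2(t)\ge cRe^{\la(2)t}$.

Suppose first that $\limsup t^{-1}\log R<\rho_*$. We argue as in \cite{KY}. By \eqref{crude},
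\[
\E|G_R(t)/\sigma_R(t)|^{2-\delta}\le Ct^{C_0}\exp\Big(\frac\delta2(\log R-\rho_*t)+O(\delta^2t)\Big),
\]
which tends to zero for small $\delta$. This is the assertion, with $v=0$.

Passing to subsequences, we may now assume $R\ge e^{\rho_*t/2}$. By \eqref{blocks} with $q=2$, we can replace $G_R(t)$ by $\sum_jX_j$, and
\[
\sigma_R^2(t)\sim N\E X^2\sim2B(2)Re^{\la(2)t}.
\]
In particular, $\log\sigma_R(t)=t\la'(2)+\frac12(\log R-\rho_*t)+O(1)$.

Let $\widehat P$ have density $X^2/\E X^2$. By \eqref{X} with $p=2+i\xi/\sqrt t$, the law of $(\log|X|-t\la'(2))/\sqrt t$ under $\widehat P$ converges to $\mathcal N(0,\la''(2))$. Put $Y=X/\sigma_R(t)$. It follows that $\widehat P(|Y|\le y)\to v$ for every fixed $y>0$. The bounded function $(e^{izy}-1-izy)/y^2$ tends to $-z^2/2$ as $y\to0$, and to zero as $|y|\to\infty$. Therefore
\[
N\big(\E e^{izY}-1\big)=(1+o(1))\,\widehat\E\,\frac{e^{izY}-1-izY}{Y^2}\longrightarrow-\frac{vz^2}2 .
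\]
This proves the convergence. The last assertion follows by taking subsequences.
\end{proof}

For the stable limit we need a local limit theorem. Let $q_t\to\alpha$ and $x_t=t\la'(q_t)+o(\sqrt t)$. Define measures $\mu_t^\pm$ on $\R$ by
\[
\mu_t^\pm(\varphi)=\sqrt t\,L^{-1}e^{-\la(q_t)t}\,\E\big[|X|^{q_t}\varphi(\log|X|-x_t);\ \pm X>0\big],
\]
and let $k_\alpha=B(\alpha)/\sqrt{2\pi\la''(\alpha)}$.

\begin{lemma}\label{llt}
\begin{itemize}
\item[(i)] If the $\varphi_t$ are continuous, $|\varphi_t(x)|\le C/(1+x^2)$, and $\varphi_t\to\varphi$ locally uniformly, then $\mu_t^\pm(\varphi_t)\to\frac12k_\alpha\int\varphi$.
\item[(ii)] If $\varphi\in L^1$ is continuous and $\hat\varphi$ is supported in a fixed compact set, then $|\mu_t^+(\varphi)-\mu_t^-(\varphi)|\le Ce^{-\kappa t}\|\varphi\|_{L^1}$ for large $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be as in (ii), with $\hat\varphi(\xi)=\int e^{-i\xi x}\varphi(x)dx$. By Fourier inversion,
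\[
\mu_t^+(\varphi)+\mu_t^-(\varphi)=\frac{\sqrt t}{2\pi}\int\hat\varphi(\xi)e^{-i\xi x_t}L^{-1}e^{-\la(q_t)t}\,\E|X|^{q_t+i\xi}d\xi .
\]
The difference is given by the same formula with $\operatorname{sgn}X$ inserted. So (ii) follows from \eqref{X} and \eqref{mel2}.

For the sum, fix a small $\delta>0$. The range $|\xi|\ge\delta$ is negligible by \eqref{mel2}. For $|\xi|<\delta$, we have $\operatorname{Re}\la(q_t+i\xi)\le\la(q_t)-c\xi^2$. Rescaling $\xi$ by $\sqrt t$ and using \eqref{X} and dominated convergence, we find the limit $k_\alpha\hat\varphi(0)$.

We finish with a classical device \cite[Chapter 10]{Br}. Let
\[
\varphi_*(x)=\frac{\sin^2x}{x^2}+\frac{\cos^2x}{(x-\pi/2)^2}\ge\frac c{1+x^2}.
\]
For each $y$, the function $\varphi_*(x)e^{iyx}$ has a compactly supported Fourier transform. By L\'evy's continuity theorem, the finite measures $\varphi_*\mu_t^\pm$ converge weakly to $\frac12k_\alpha\varphi_*(x)dx$. Integrating $\varphi_t/\varphi_*$ gives (i).
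\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By definition, $e^{\la(\alpha_t)t}b_t^{-\alpha_t}=\sqrt t/R$. So \eqref{blocks} with $q=\alpha_t$ allows us to replace $G_R(t)$ by $\sum_jX_j$. Put $Y=X/b_t$ and $x_t=\log b_t$. Choose $q_t$ with $|q_t-\alpha_t|\le2/t$ and $|q_t-1|\ge1/t$.

Since $NL\sim2R$, we have $NLe^{\la(q_t)t-q_tx_t}/\sqrt t\to2$. Thus, for a function $\psi$ with $\psi(0)=0$,
\begin{equation}\label{psi}
N\E\psi(Y)=(2+o(1))\big(\mu_t^+(\varphi_t^+)+\mu_t^-(\varphi_t^-)\big),\qquad\varphi_t^\pm(x)=e^{-q_tx}\psi(\pm e^x).
\end{equation}
Take $\psi(y)=e^{izy}-1-izye^{-y^2}$. As $0<\alpha<2$, the functions $\varphi_t^\pm$ decay exponentially, uniformly for large $t$. Lemma \ref{llt}(i) gives
\[
N\E\psi(Y)\to-K_{\alpha,\sigma}|z|^\alpha,\qquad K_{\alpha,\sigma}=k_\alpha\int_\R\frac{1-\cos y}{|y|^{1+\alpha}}dy .
\]

It remains to show that $N\E[Ye^{-Y^2}]\to0$. Since $\E Y=0$, we may use \eqref{psi} with $\psi(y)=y(e^{-y^2}-\one_{\{q_t>1\}})$. Then $\varphi_t^\pm=\pm\varphi_t$, where
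\[
\|\varphi_t\|_{L^1}\le\frac C{|q_t-1|}\le Ct,\qquad\hat\varphi_t(\xi)=\frac12\,\Gamma\Big(\frac{1-q_t-i\xi}2\Big),
\]
and $\Gamma$ is Euler's function. Split $\hat\varphi_t$ with a smooth, compactly supported cutoff equal to one near $\xi=0$. The low-frequency part contributes $O(te^{-\kappa t})$ by Lemma \ref{llt}(ii). The high-frequency part stays away from the pole of $\Gamma$, so it converges in the Schwartz space. Its contributions to $\mu_t^+$ and $\mu_t^-$ cancel in the limit by Lemma \ref{llt}(i). Hence $N(\E e^{izY}-1)\to-K_{\alpha,\sigma}|z|^\alpha$, and the theorem follows.
\end{proof}

\section{Appendix: Proof of Lemma \ref{exps}}

Let $\mathcal S$ be the set of unit vectors of $\cH$ supported in $[0,1]$. By \eqref{norms} and finite speed of propagation, $Z_t(p)$ is comparable, up to a power of $1+t$, with $\sup_{f\in\mathcal S}\E\|U_tf\|_\cH^p$. By H\"older's inequality, $\la$ is then convex and $\la(p)/p$ is nondecreasing. The rest of the proof has five steps.

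\medskip\noindent
{\it Step 1: $\la(2)=1/\sqrt2$, $\la>0$, and $\la(3)/3>\la(2)/2$.}
The function $m(t)=\E\|(U_tf)_0\|_{L^2}^2$ solves the renewal equation
\[
m(t)=\|(S_tf)_0\|_{L^2}^2+\frac12\int_0^t(t-s)m(s)ds .
\]
Together with \eqref{lin}, this gives $\la(2)=1/\sqrt2$.

Now take $f=2e_0$ and the coordinates $a=(t+x)/\sqrt8$, $b=(t-x)/\sqrt8$. On the forward light cone, $v(a,b)=(U_tf)_0(x)$ solves
\[
v(a,b)=1+\int_0^a\int_0^bv\,d\widetilde W,
\]
where $\widetilde W$ is a standard white noise. The chaos expansion of $v$ runs over chains that increase in both coordinates. So the integral is an It\^o integral in either variable, and $v$ is a martingale in each.

Let $Y_a=\int_0^\infty e^{-b}v(a,b)^2db$. It\^o's formula gives $dY=Y\,da+dM$, where $M$ is a martingale. By the Cauchy--Schwarz inequality,
\begin{align*}
\frac{d\langle M\rangle}{da}&=4\int_0^\infty v(a,r)^2\Big(\int_r^\infty e^{-b}v(a,b)db\Big)^2dr\\
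&\le4\int_0^\infty e^{-r}v(a,r)^2\int_r^\infty e^{-b}v(a,b)^2db\,dr=2Y^2 .
\end{align*}
For $0<k\le1$, the drift of $Y^k$ is therefore at least $(k+k(k-1))Y^k=k^2Y^k$. Thus $\E(\int_a^{a+1}Y)^k\ge\int_a^{a+1}\E Y^k\ge e^{k^2a}$. On the other hand, $t=\sqrt2(a+b)$, so \eqref{reg} gives
\[
\E\Big(\int_a^{a+1}Y\Big)^k\le C\sum_{n\ge0}e^{-k(n/\sqrt2-a-1)_+}\,\E\|U_nf\|_\cH^{2k}.
\]
If $\la(2k)\le0$, the right side is at most $e^{o(a)}$, a contradiction. So $\la>0$ on $(0,2]$, hence everywhere.

Finally, It\^o's formula in $a$ and the martingale property in $b$ give
\[
\E v(a,b)^3=1+3\int_0^a\int_0^b\E\big[v(a',b)v(a',r)^2\big]drda'=1+3\int_0^a\int_0^b\E v^3 .
\]
So $\E v(a,b)^3=\sum_n(3ab)^n/n!^2$, which equals $e^{t\sqrt{3/2}+o(t)}$ at $x=0$. By Burkholder's inequality, it is at most $C+C\E(\int_0^t\|U_sf\|_\cH^2ds)^{3/2}\le e^{\la(3)t+o(t)}$. Therefore $\la(3)\ge\sqrt{3/2}>\frac32\la(2)$.

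\medskip\noindent
{\it Step 2: Construction of $A_p$.}
We use a weighted average in the spirit of Patterson \cite{Pa}. Write $\la=\la(p)$. For $\eta\in(0,1)$ and $T>0$, let
\[
B(f)=\int_0^\infty e^{-\eta|t-T|-\la t}\,\E\|U_tf\|_\cH^p\,dt,\qquad B_*=\sup_{\mathcal S}B<\infty .
\]
By \eqref{reg}, $B_*\ge ce^{-\la T}\sup_{\mathcal S}\E\|U_{T+1}f\|_\cH^p=e^{o(T)}$. Choose $T\ge\eta^{-2}$ with $B_*\ge e^{-\eta T/2}$, and set $A^\eta=B/B_*$.

This function is translation invariant and $p$-homogeneous, and its power $1/(p\vee1)$ is subadditive. In particular, $A^\eta(f)\le CD^C\|f\|_\cH^p$ on states of width $D$. For fixed $s$, the Markov property gives
\begin{equation}\label{approx}
e^{-\la s}\,\E A^\eta(U_sf)=e^{O(\eta s)}A^\eta(f)+O\big(e^{-\eta T/2}\|f\|_\cH^p\big).
\end{equation}
By the Arzel\`a--Ascoli theorem, $A^\eta$ converges along a sequence $\eta\to0$ to a function $A_p$, uniformly on compact sets of states with supports in a bounded interval. By dominated convergence, $\E A_p(U_sf)=e^{\la s}A_p(f)$.

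Suppose $A_p\equiv0$, and pick $f_\eta\in\mathcal S$ with $A^\eta(f_\eta)\ge1/2$. The laws of $U_sf_\eta-S_sf_\eta$ are tight by \eqref{reg}, so $\E A^\eta(U_sf_\eta-S_sf_\eta)\to0$. Then \eqref{approx} gives $e^{\la s}/2\le C(1+s)^C$ for every $s$, which contradicts $\la>0$. Thus $A_p\not\equiv0$.

\medskip\noindent
{\it Step 3: The upper bound on $A_p$.}
For $p\le1$ it follows from subadditivity. Let $p>1$, $r=p\wedge2$ and $N=A_p^{1/p}$. The seminorm $N$ is a limit of seminorms induced by linear maps into $L^p$ spaces of $\cH$-valued functions. These spaces have type $r$, that is,
\[
\Big(\E\Big\|\sum\xi_i\Big\|^p\Big)^{1/p}\le C_p\Big(\sum(\E\|\xi_i\|^p)^{r/p}\Big)^{1/r}
\]
for independent centered $\xi_i$. The states $\phi_i(U_1f-S_1f)$ are centered and split into a bounded number of independent families. Hence
\[
e^{\la/p}N(f)=\big(\E N(U_1f)^p\big)^{1/p}\le N(S_1f)+C\|f\|_r .
\]
Iterating, and using $\la>0$, we obtain $N(f)\le C\sum_ke^{-\la k/p}\|S_kf\|_r\le C\|f\|_r$.

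\medskip\noindent
{\it Step 4: The lower bound on $A_p$.}
The set $\mathcal Z=\{A_p=0\}$ is a translation invariant linear space, closed under limits with supports in a bounded interval. If $f\in\mathcal Z$, then $U_tf\in\mathcal Z$ a.s. Hence $S_tf=\E U_tf\in\mathcal Z$, and $(0,Vf_0)\in\mathcal Z$ by Lemma \ref{kick}.

If $\mathcal Z\ne\{0\}$, it therefore contains $(0,\one_B/|B|)$ for sets $B$ shrinking to a point. So it contains all $e_x$, and then all $S_te_x$. By \eqref{lin}, $e^{\la t}A_p(g)=A_p(S_tg)$ for every $g$, which forces $A_p\equiv0$. Thus $A_p(f)>0$ for all $f\ne0$.

To make this uniform, let $U'$ be the flow obtained by resampling the noise in $[0,1]\times[z-2,z+2]$. We claim that
\begin{equation}\label{resample}
\E A_p(U_1f-U_1'f)\ge c_K|f|_z^p\qquad\text{if }\sup_{|y-z|\le5}|f|_y\le K|f|_z .
\end{equation}
We may assume $z=0$ and $|f|_0=1$. The state $\Delta=U_1f-U_1'f$ is supported in $[-3,3]$, and $\E\|\Delta\|_{\cH^+}^4\le CK^4$. Let $g(r,x)=(S_rf)_0(x)$. By It\^o's isometry and Jensen's inequality,
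\[
\E\|\Delta\|_\cH^2\ge c\int_0^1\int_{-2}^2g^2\,dxdr .
\]
The function $\chi g$ solves the wave equation with data $\chi f$ and forcing $\chi''g-2\partial_x(\chi'g)$. The norm of this forcing in $L^2(0,1;H^{-1})$ is at most $C\|g\|_{L^2([0,1]\times[-2,2])}$. Plancherel's theorem and Duhamel's formula give
\[
1=\|\chi f\|_\cH^2\le C\int_0^1\|(S_r\chi f)_0\|_{L^2}^2dr\le C\int_0^1\int_{-2}^2g^2\,dxdr .
\]
By the Paley--Zygmund and Markov inequalities, $\Delta$ lies with probability at least $c_K$ in a compact set that depends only on $K$ and does not contain zero. This proves \eqref{resample}.

The left side of \eqref{resample} is at most $CA_p(f)$. Choosing $z$ with $|f|_z=\|f\|_\infty$ completes the proof of (ii).

\medskip\noindent
{\it Step 5: $\la(p)/p$ is strictly increasing.}
Suppose not. By convexity and Step 1, there are $\gamma$ and $\alpha\in(0,3)$ such that $\varphi(p)=\la(p)-\gamma p$ vanishes on $(0,\alpha]$ and is positive on $(\alpha,\infty)$. We will show that rare local peaks make the martingale $e^{-\gamma\alpha t}A_\alpha(U_tf)$ fluctuate too much for this to hold.

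Fix a small $\delta>0$ and a point $q\in(\alpha,\alpha+\delta)$ at which $\varphi$ is differentiable. Then $v=\varphi'(q)>0$. For large $D$, define $\ell$ by $e^{\alpha v\ell}=D^4$. Let $f$ have width $D$ and $\|f\|_\alpha=1$. Put
\[
\xi_y=e^{-\gamma\ell}|U_\ell f|_y,\qquad Y=e^{-\gamma\alpha\ell}A_\alpha(U_\ell f)/A_\alpha(f).
\]
Then $\E Y=1$. As $\alpha<3$, Step 3 gives $A_\alpha(f)\le CD^{1/2}$, and so
\begin{equation}\label{Y}
Y\ge cD^{-1/2}\sup_y\xi_y^\alpha .
\end{equation}

Call $z$ \emph{good} if $|f|_y\le K(1+|y-z|)^{2/\alpha}|f|_z$ for all $y$. By \eqref{norms}, the other points contribute at most $CK^{-\alpha}$ to $\int|f|_z^\alpha dz=1$. Fix $K$ so that this is at most $1/2$. For every $p>0$, uniformly in $f$ and in good $z$,
\begin{equation}\label{laplace}
\int_{|y-z|\le\ell+4}\E\big(\xi_y/|f|_z\big)^pdy=e^{\varphi(p)\ell+o(\ell)}.
\end{equation}
For the upper bound, cut off $f$ at distance $2\ell+7$ from $z$ and use the definition of $\la(p)$. For the lower bound, note that $U_\ell f-U_\ell'f=U_{1,\ell}(U_1f-U_1'f)$ is supported within distance $\ell+2$ of $z$. Therefore, by (ii) and \eqref{resample},
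\[
\int_{|y-z|\le\ell+4}\E|U_\ell f|_y^pdy\ge c\,\E\|U_\ell f-U_\ell'f\|_p^p\ge c\ell^{-C}e^{\la(p)\ell}|f|_z^p .
\]

Apply Chebyshev's inequality with \eqref{laplace} at exponents slightly above and below $q$. It shows that, for $p=q$, all but a vanishing fraction of \eqref{laplace} comes from $|\log(\xi_y/|f|_z)-v\ell|\le\delta v\ell$. Since $\varphi(q)>0$, it follows that for large $D$,
\begin{equation}\label{peak}
P\Big(\sup_{|y-z|\le\ell+4}\xi_y^\alpha\ge|f|_z^\alpha D^{4(1-\delta)}\Big)\ge e^{-q(1+\delta)v\ell}=D^{-4(1+\delta)q/\alpha}.
\end{equation}

The points with $|f|_z^\alpha<1/(8D)$ contribute at most $1/4$ to $\int|f|_z^\alpha dz$. Sort the remaining good points into $O(\log D)$ dyadic levels. We find a number $\eta\ge c/D$ and $n\le2D$ good points, at mutual distances greater than $4\ell+12$, such that $|f|_z^\alpha\ge\eta$ at each of them and $n\eta\ge c/\log^2D$.

The events in \eqref{peak} at these points are independent. At least one of them occurs with probability at least $\frac12nD^{-4(1+\delta)q/\alpha}$. In that case \eqref{Y} gives $Y\ge c\eta D^{4(1-\delta)-1/2}\ge2$. For small $\delta$ and large $D$, we conclude that
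\[
\E[Y;Y\ge2]\ge cn\eta\,D^{-1/2+4(1-\delta)-4(1+\delta)q/\alpha}\ge D^{-3/4}.
\]
Since $\sqrt y=\frac12(1+y)-\frac12(\sqrt y-1)^2$, this yields $\E\sqrt Y\le1-cD^{-3/4}$. By homogeneity, the bound holds for every nonzero state of width $D$.

Fix $f\in\mathcal S$ and iterate the bound $k=\lfloor(D-1)/(2\ell)\rfloor$ times. The state keeps width $D$ throughout. With $T=k\ell$, we obtain
\[
e^{-\gamma\alpha T/2}\,\E\sqrt{A_\alpha(U_Tf)}\le C\exp\big(-cD^{1/4}/\log D\big).
\]
However, $A_{\alpha/2}\le CD\sqrt{A_\alpha}$ on states of width $D$, and $\la(\alpha/2)=\gamma\alpha/2$. So the left side is at least $c/D$. This contradiction completes the proof. \qed

\end{document}
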